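\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\ii}{\mathrm i}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\sD}{\mathscr D}
\newcommand{\gr}{\mathrm{Gr}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\MHM}{\mathrm{MHM}}
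\newcommand{\td}{\mathrm{td}}
\newcommand{\Sign}{\mathrm{Sign}}
\newcommand{\Pn}{\mathrm{Pn}}
\newcommand{\hC}{\widehat{MHC}_y}
\newcommand{\hT}{\widehat{MHT}_1}

\title[The integral Hodge index theorem]{The integral Hodge index theorem for singular varieties and their finite quotient spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an integral form of the characteristic class Hodge index theorem proposed by Brasselet--Sch\"urmann--Yokura. For every compact pure-dimensional complex algebraic variety, we compute the fundamental class in the symmetric $L$-homology of $\R$ from the Hodge filtration of the intersection Hodge module. No prime is inverted. The result applies to all quotients $X/G$ of pure-dimensional projective varieties by finite groups, with no hypothesis on the fixed point sets. After tensoring with $\Q$ it becomes the equality $L_*=IT_{1*}$, recently proved by Tan. We lift the Hodge--Chern class to connective $K$-homology, and show that the lift computes the signature modulo $k$ of any Hodge module on any $\Z/k$-manifold.
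\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In \cite{BSY}, Brasselet, Sch\"urmann and Yokura proposed that the Hodge index theorem holds for singular varieties at the level of characteristic classes.
\begin{conjecture}\label{BSY}
Every compact pure-dimensional complex algebraic variety $X$ satisfies
\[L_*(X)=IT_{1*}(X)\quad\text{in }H_*(X,\Q).\]
\end{conjecture}
The left side is the Goresky--MacPherson $L$-class \cite{GM}. The right side is $\td_{2*}MHC_1(IC'^H_X)$. Here $IC'^H_X=IC^H_X[-\dim X]$, the map $\td_{2*}$ is the Todd class transformation followed by multiplication by $2^{-l}$ on $H_{2l}$, and
\[MHC_y(M)=\sum_p[\gr^F_{-p}\DR(M)]\,(-y)^p\in G_0(X)[y^{\pm1}].\]

The conjecture was proved for finite quotients of projective manifolds in \cite{CMSS}, for rational homology manifolds in \cite{FP,FPS}, and for toric varieties, Schubert varieties and varieties of dimension at most three in \cite{AMS}. For a finite group $G$ acting on a singular projective variety $X$, Aligholi \cite[Thms.~1.7, 1.8]{A} obtained it for $X/G$ under either of two hypotheses. The first is an equivariant $K$-theoretical conjecture for $X$. The second is the conjecture for the fixed point sets, together with a normal nonsingularity condition. Tan \cite{T} has since proved Conjecture \ref{BSY} in general, with its extension to mixed Hodge modules.

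These results are equalities in rational homology, while the $L$-class has a canonical integral refinement. Let $\LL$ be the $4$-periodic symmetric $L$-spectrum of $\R$, and put $\LL_{ev}(X)=\LL_0(X)\oplus\LL_2(X)$. Ranicki \cite{Ra} for manifolds, and Banagl--Laures--McClure \cite{BLM} for Witt spaces, constructed a fundamental class whose image
\[[X]_\LL\in\LL_{ev}(X)\]
has rationalization $L_*(X)$. One has $\LL[\frac12]\simeq KO[\frac12]$, and $\LL_{(2)}$ is a sum of shifts of $H\Z_{(2)}$ \cite{TW}. So this class carries odd torsion in $KO$-homology and $2$-torsion in ordinary homology. Our aim is to compute all of it by Hodge theory.

For this we first refine the Hodge-theoretic side. Let $CK_*(X)$ be algebraic connective $K$-homology, with Bott element $\beta$, and set $y=\beta-1$. A class in $CK_l(X)$ has an image in $G_0(X)$. Multiplying that image by $(1+y)^l$ defines a map $CK_*(X)[y^{-1}]\to G_0(X)[y^{\pm1}]$.

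\begin{theorem}\label{lift}
For compact varieties $X$, the transformation $MHC_y$ lifts to a homomorphism
\[\hC:K_0(\MHM(X))\to CK_*(X)[y^{-1}]\]
which commutes with projective pushforward. For projective $X$, it is obtained by restricting to the zero section the class of the graded sheaf $\gr^F\cM$ on a cotangent bundle.
\end{theorem}

Let $\Omega^\sigma(X)=\Omega_*(X)\otimes_{\Omega_*(pt)}\Z$, where $\Omega_*$ is algebraic cobordism and $\Omega_*(pt)\to\Z$ is the signature. There are comparison maps
\[CK_*(X)[y^{-1}]\xrightarrow{\ \Theta\ }\Omega^\sigma(X)\xrightarrow{\ \nu\ }\LL_{ev}(X).\]
The first sets $y=1$ and is an integral form of $\td_{2*}$ (Section \ref{comparison}). The second is $\nu[f:Y\to X]=f_*[Y]_\LL$. We put $\hT=\Theta\circ\hC$.

\begin{theorem}[Integral Hodge index theorem]\label{main}
For every compact pure-dimensional complex algebraic variety $X$,
\[[X]_\LL=\nu\bigl(\hT(IC'^H_X)\bigr)\quad\text{in }\LL_{ev}(X).\]
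In particular, $[X]_\LL$ is an integral combination of fundamental classes of smooth projective varieties mapping to $X$.
\end{theorem}

As in the work of Morgan--Sullivan \cite{MS}, a class in $\LL_{ev}(X)$ is determined by signatures modulo $k$ on $\Z/k$-manifolds, which we call \emph{test cycles} (Definition \ref{test}). A test cycle $Z$ assigns a number $\sigma_Z\in\Z/k$ to each element of $\Omega^\sigma(X)$. Through polarizations, it also assigns one to each mixed Hodge module. We deduce Theorem \ref{main} from the following statement.

\begin{theorem}\label{modules}
Let $X$ be a compact variety, $M\in K_0(\MHM(X))$, and $Z$ a test cycle modulo $k\geq0$. Then
\[\sigma_Z(M)=\sigma_Z\bigl(\hT(M)\bigr)\quad\text{in }\Z/k.\]
\end{theorem}

For quotient spaces this gives an unconditional and integral form of the theorems of \cite{A}.

\begin{corollary}\label{quotient}
Let a finite group $G$ act algebraically on a pure-dimensional projective variety $X$, with quotient map $\pi$. For an irreducible representation $\rho$, put $M_\rho=\mathrm{Hom}_G(\rho,\pi_*IC'^H_X)$. Then
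\[[X/G]_\LL=\nu\bigl(\hT(M_{\mathrm{triv}})\bigr).\]
If $Z$ is a test cycle modulo $k$ on $X/G$ and $X_Z$ is its transverse fibre product with $X$, then
\[\Sign_G(X_Z)=\sum_\rho\sigma_Z\bigl(\hT(M_\rho)\bigr)\,\rho\quad\text{in }R(G)/k.\]
\end{corollary}

Two finite quotients of smooth surfaces explain the form of these statements. By Example \ref{ex1}, the class of $MHC_1(M)$ in integral topological $K$-homology does not determine the numbers $\sigma_Z(M)$. By Example \ref{ex2}, Theorem \ref{main} fails for the $L$-theory of $\Q$. We do not treat the equivariant $K$-theoretical conjecture of \cite{A}.

The proof has two main steps. First, any variation of Hodge structure is, up to terms of smaller support, the limit of a family of \emph{clean} variations, whose local monodromies do not have the eigenvalue $1$. Both sides of Theorem \ref{modules} are preserved in the limit. Second, the signatures of a clean variation come from a universal characteristic class of its Hodge bundles and boundary divisors. That class lives on a product of Grassmannians, where there is no torsion, and it is determined by local systems of finite order on projective spaces. Neither Tan's theorem nor an index theorem is used.

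Several ingredients have earlier sources. The definition of $\hC$ is modelled on the microlocal description of MacPherson's Chern class \cite{Gi,AMSS}, and its specialization refines that of \cite{S2}. The treatment of polarizations follows \cite{FPS}. Twisting by a Kummer local system to make an extension clean is a classical device. The reduction to normal crossings, and a truncation of the period map like the one in Lemma \ref{hodgebundles}, also occur in \cite{T}. So does the comparison of $L$-theory with the $K$-theory of $C^*$-algebras, of which we need only the consequence that $L$-groups are homotopy invariant.

\section{Conventions and Notation}\label{conventions}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item We write $\ii=\sqrt{-1}$. Hermitian forms are linear in the first variable and may be indefinite. The signature of a degenerate form is that of its nondegenerate quotient.

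\item We use Saito's algebraic mixed Hodge modules \cite{Sa1,Sa2} with real coefficients, so local monodromies are quasi-unipotent. As in \cite{PPS}, a \emph{complex} Hodge module is a real one with an endomorphism $J$ such that $J^2=-1$. Its perverse sheaf $K$ and its filtered right $\sD$-module $(\cM,F)$ are the $\ii$-eigenspaces of $J$. Polarizations are taken $J$-invariant. Saito's cohomological functors apply to such pairs, and a real module $M$ is regarded as the pair $M\otimes_\R\CC$. From now on, Hodge modules and variations are complex, including in the notation $\MHM(X)$ and in the theorems above.

\item Signs are those of \cite[\S\S1.4, 2.2]{Sa3}, and Tate twists are omitted from pairings. Let $S$ polarize a pure module $M$ of weight $w$. We use the following facts.
\begin{enumerate}[label=(P\arabic*)]
\item If $M=V[d]$ is a variation on a smooth variety of dimension $d$, then $S=(-1)^{d(d-1)/2}Q$. The flat Hermitian form $H=\ii^{w-d}Q(\cdot,\bar\cdot)$ makes the Hodge decomposition orthogonal and has sign $(-1)^p$ on $V^{p,q}$.
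\item If $f$ is projective with relatively ample class $\eta$, then hard Lefschetz holds, and $(-1)^{l(l-1)/2}f_*S(\cdot,\eta^l\cdot)$ polarizes the primitive part of $\mathcal H^{-l}f_*M$, of weight $w-l$.
\item Let $\psi$ denote nearby cycles, shifted so as to preserve perverse sheaves. The weight filtration of $\psi M$ is the monodromy filtration of $N$ centred at $w-1$, and $\psi S(\cdot,N^l\cdot)$ polarizes the primitive part of $\gr^W_{w-1+l}\psi M$.
\end{enumerate}

\item In the \emph{normal crossing situation}, $Y$ is smooth projective of dimension $n$, and $D=D_1+\dots+D_r$ is a normal crossing divisor with each $D_i$ smooth. We put $L_i=\cO(D_i)$, with canonical section $s_i$. We are given a polarized variation $V$ on the complement $j:Y\setminus D\to Y$. Its Deligne extension with residue eigenvalues in $[0,1)$ is $\overline V$, and $\cE^p=\gr_F^p\overline V$ are vector bundles. We write $[j_*V]=(-1)^n[j_*(V[n])]$. We call $V$ \emph{clean} if none of the local monodromies $T_i$ around the $D_i$ has the eigenvalue $1$. Then $j_!V=Rj_*V$, and $j_*(V[n])$ is pure.
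\end{enumerate}

\section{Comparison of connective $K$-homology, cobordism, and $L$-homology}\label{comparison}
\subsection{Connective $K$-homology}
Let $CK_*(X)=\Omega_*(X)\otimes_{\Omega_*(pt)}\Z[\beta]$, where $[Y]$ acts on $\Z[\beta]$ as $\chi(\cO_Y)\beta^{\dim Y}$ \cite{LM}. The formal group law is $x+x'-\beta xx'$. Vector bundles act on this theory, with $[L]=(1-\beta c_1(L))^{-1}$ for a line bundle. For a closed subset $\Lambda$ of a smooth quasi-projective variety $W$, put $CK^d_\Lambda(W)=CK_{\dim W-d}(\Lambda)$.

\begin{theorem}[Dai--Levine \cite{DL}]\label{DL}
The natural map $CK^d_\Lambda(W)\to G_0(\Lambda)$ commutes with projective pushforward, with pullback with supports along morphisms of smooth varieties, and with the action of vector bundles. It is an isomorphism if $\Lambda$ has codimension at least $d$.
\end{theorem}

The last assertion holds because $CK_l(\Lambda)$ is the image of the Grothendieck group of sheaves with support of dimension $\leq l$ in that of sheaves with support of dimension $\leq l+1$. Thus a sheaf supported in codimension $\geq d$ has a class in $CK^d$. Identities between such classes can be checked in $G_0$, provided the supports keep codimension $\geq d$.

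\subsection{The map $\Theta$}
Let $c(T_Y)$ be the total Chern class in algebraic cobordism. The twisting construction of \cite[\S7.4]{LM} gives a multiplicative natural transformation
\[\Omega_*(X)\to\Omega^\sigma(X),\qquad [f:Y\to X]\mapsto f_*\bigl(c(T_Y)\cap[Y]\bigr).\]
Let $L_*:\Omega^\sigma(X)\to H_*(X,\Q)$ send $[f]$ to $f_*L_*(Y)$. In terms of the ordinary Chern roots $x$ of $T_Y$,
\begin{equation}\label{todd}
L_*\bigl(c(T_Y)\cap[Y]\bigr)=\prod(1+\tanh x)\frac{x}{\tanh x}\cap[Y]=2^{\dim Y}\td_{2*}(\cO_Y).
\end{equation}
In particular, the signature of $c(T_Y)\cap[Y]$ is $2^{\dim Y}\chi(\cO_Y)$. So the transformation induces
\[\Theta:CK_*(X)[y^{-1}]\to\Omega^\sigma(X),\qquad \beta\mapsto2,\quad y\mapsto1.\]
If $x$ and $u$ are the first Chern classes of a line bundle in the two theories, the Riemann--Roch formula for the twist reads
\begin{equation}\label{RR}
\Theta(x\cap a)=\frac{u}{1+u}\cap\Theta(a).
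\end{equation}
By \eqref{todd}, $L_*\Theta=2^l\td_{2*}$ on $CK_l(X)$. Hence Theorem \ref{lift} gives $L_*\hT=\td_{2*}MHC_1$, and Theorem \ref{main} tensored with $\Q$ is Conjecture \ref{BSY}.

\subsection{$L$-homology and test cycles}
An \emph{ambient manifold} for a compact variety $X$ is an oriented even-dimensional manifold $P$ with an embedding $X\subset P$. We require the embedding to extend locally, in affine charts of $X$, to a smooth embedding of an open subset of affine space. Ambient manifolds exist by a partition of unity argument. If $X$ is smooth we may take $P=X$.

\begin{definition}\label{test}
A \emph{test cycle modulo $k$} on $X$ is a smooth map $g:Z\to P$ to an ambient manifold such that:
\begin{enumerate}
\item $Z$ is oriented of even dimension, and $g^{-1}(X)$ is compact;
\item $\partial Z$ is identified with $k$ copies of one oriented manifold, and $g$ is the same on all copies.
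\end{enumerate}
For $k=0$ there is no boundary, and $\Z/0=\Z$.
\end{definition}

Transversality always refers to both $g$ and $g|_{\partial Z}$. It can be achieved by a small homotopy. If $Y$ is smooth projective and $f:Y\to X$ is transverse to $g$, then $f^*Z=Z\times_PY$ is a compact test cycle in $Y$. Put $\sigma_Z[f]=\Sign(f^*Z)\bmod k$. By Novikov additivity this is a bordism invariant, and by the K\"unneth formula it defines
\[\sigma_Z:\Omega^\sigma(X)\to\Z/k.\]
If $X$ is pure-dimensional and $g$ is transverse to its strata, then $g^{-1}(X)$ is a compact Witt space with boundary. Let $\sigma_Z(X)$ be its signature modulo $k$.

\begin{proposition}\label{detect}
Let $X$ be pure-dimensional and $a\in\Omega^\sigma(X)$. If $\sigma_Z(a)=\sigma_Z(X)$ for all test cycles, then $\nu(a)=[X]_\LL$.
\end{proposition}
\begin{proof}
The fundamental class is induced by maps of ring spectra $MSO\to MWITT\to\LL$ which give the signature on coefficients \cite{BLM,B}. Recall that $\LL_*(pt)$ is a Laurent polynomial ring over $\Z$ on a generator of degree $4$.

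We claim that the pairings with the groups $MSO^*(X;\Z/k)$ detect every element of $\LL_*(X)$. The map $\LL^m(X;\Q/\Z)\to\mathrm{Hom}(\LL_m(X),\Q/\Z)$ is a transformation of cohomology theories which is bijective for a point. So it is bijective, and the groups $\LL^*(X;\Z/k)$ detect every element. It remains to see that they are generated over $\LL_*(pt)$ by the image of $MSO^*(X;\Z/k)$. Away from $2$ this is Landweber exactness of the signature, which holds because $\Sign(\PP^{p-1})=1$ for odd primes $p$. At $2$, the map from oriented bordism to homology is onto for every finite spectrum. We apply this to the smash product of the dual of $X_+$ with a Moore spectrum. The image of $MSO$ then generates the $E_2$-term of the Atiyah--Hirzebruch spectral sequence for $\LL_{(2)}$, and the claim follows.

By duality, $MSO^{2c}(X;\Z/k)$ is the bordism group of $\Z/k$-manifolds of codimension $2c$ over $(P,P\setminus X)$. Its elements are represented by test cycles, and the pairing with Witt bordism is transverse intersection \cite{BRS}. The image in $\LL_*(pt;\Z/k)$ of an even-dimensional $\Z/k$-Witt space is its signature modulo $k$. Indeed, coning off the $k$ boundary copies gives a closed Witt space with the same class and the same signature \cite{Si}.

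For degree reasons, a class of odd degree pairs trivially with $\LL_{ev}(X)$. A class of even degree can pair nontrivially with only one of its two summands. The hypothesis therefore says that both components of $\nu(a)-[X]_\LL$ pair to zero with everything.
\end{proof}

\section{The connective Hodge--Chern class}
\subsection{Definition and functoriality}
Let $X$ be closed in a smooth projective variety $W$ of dimension $n$, and let $M\in\MHM(X)$ have filtered right $\sD_W$-module $(\cM,F)$. On $W\times\PP^m$, the module
\[\cG(M)=\bigoplus_p\gr_p^F\cM\boxtimes\cO(p)\]
over $\mathrm{Sym}(T_W\boxtimes\cO(1))$ is a coherent sheaf on the total space $T^*W(-1)$ of $T^*W\boxtimes\cO(-1)$. Its support lies over $X$ and has codimension $n$, since $\cM$ is holonomic. By Theorem \ref{DL} it has a class in $CK^n$ with supports. This class is additive in $M$, because $\gr^F$ is exact on Hodge modules.

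Put $\xi=c_1(\cO(1))$. The pullback of this class to the zero section has the form
\begin{equation}\label{series}
\sum_{l=0}^m c_l(M)\,\xi^l\in CK_m(X\times\PP^m),\qquad c_l(M)\in CK_l(X).
\end{equation}
Since $\cG(M)$ is flat over $\PP^m$, restriction to a hyperplane shows that $c_l(M)$ does not depend on $m\geq l$.

The Koszul resolution of the zero section identifies the image of \eqref{series} in $G_0(X\times\PP^m)$ with $MHC_y(M)$ evaluated at $-y=[\cO(-1)]$. So the image of $c_l(M)$ in $G_0(X)$ is the coefficient of $(1+y)^l$ in the Taylor expansion of $MHC_y(M)$ at $y=-1$. If $MHC_y(M)$ is a polynomial, then $c_l(M)=0$ for $l\gg0$, because $CK_l(X)=G_0(X)$ for $l\geq\dim X$. The Tate twist $M(-1)$ multiplies \eqref{series} by $[\cO(-1)]=1-\beta\xi$. We may therefore define
\[\hC(M)=(-y)^{-a}\sum_lc_l\bigl(M(-a)\bigr),\qquad a\gg0.\]
This is a lift of $MHC_y(M)$.

\begin{proof}[Proof of Theorem \ref{lift}]
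Let $f:W'\to W$ be a morphism of smooth projective varieties which maps $X'$ to $X$, and let $M\in\MHM(X')$. Consider
\[T^*W'(-1)\xleftarrow{\ f_d\ }f^*T^*W(-1)\xrightarrow{\ f_\pi\ }T^*W(-1).\]
Let $\Lambda'$ be the support of $\cG(M)$, and $\Lambda=f_\pi f_d^{-1}\Lambda'$. Over each point of $\PP^m$ the set $\Lambda$ is isotropic \cite[Prop.~8.3.11]{KS}, so it has codimension at least $\dim W$. Laumon's formula for the graded direct image \cite{La} and Saito's strictness theorem give
\[f_{\pi*}f_d^*[\cG(M)]=\sum_l(-1)^l[\cG(\mathcal H^lf_*M)]\]
in $G_0(\Lambda)$. By Theorem \ref{DL} this also holds in $CK_\Lambda^{\dim W}$. Now restrict to the zero section. Since $f_\pi$ is transverse to it, and $f_d$ preserves zero sections, we get $\hC(f_*M)=f_*\hC(M)$. Comparing two embeddings with their product shows that $\hC$ is independent of the embedding. Graph embeddings then give functoriality for all morphisms of projective varieties.

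Now let $X$ be any compact variety. By Chow's lemma and Noetherian induction, there are a projective variety $X''$, a map $e:X''\to X$, and a partition of $X$ into locally closed pieces over which $e$ has sections. Restriction to the pieces and direct image with compact supports define a right inverse $\iota_!$ of $e_*$ on Grothendieck groups. So every class on $X$ is $p_*M'$ for some $p:X'\to X$ with $X'$ projective. We set $\hC(p_*M')=p_*\hC(M')$.

To see that this is well defined, suppose $p_*M'=0$. The sections pull back to sections of $X'\times_XX''\to X'$. They give a class on the projective variety $X'\times_XX''$ whose two direct images are $M'$ and $\iota_!p_*M'=0$. Hence $p_*\hC(M')=e_*\hC(0)=0$. Functoriality and the lifting property follow from the projective case.
\end{proof}

\subsection{The normal crossing case}
For a vector bundle $E$ with cobordism Chern roots $u$, put
\[\tau(E)=\sum_u\frac{1+u}{1-u}.\]
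This is an integral power series in the Chern classes.

\begin{proposition}\label{ncformula}
In the normal crossing situation,
\[\hT[j_*V]=\sum_p(-1)^p\tau(\cE^p)\prod_{i=1}^r\bigl(1+c_1(L_i)\bigr)\cap[Y].\]
\end{proposition}
\begin{proof}
After a Tate twist we may assume $\cE^p=0$ for $p<0$. By \cite[3.11]{Sa2}, the filtered de Rham complex of $j_*(V[n])$ is represented by $\overline V\otimes\Omega_Y^\bullet(\log D)[n]$. The induced complex of right $\sD_Y$-modules is then a filtered resolution of $\cM$ \cite[\S2.2]{Sa1}.

Let $U=\Omega^1_Y(\log D)\boxtimes\cO(-1)$, and let $\kappa$ be the tautological section of its pullback to $T^*Y(-1)$. Passing to the associated graded, $\cG$ is resolved by
\[\bigoplus_p\cE^p\boxtimes\cO(-p)\otimes\Lambda^\bullet U[n].\]
The differential is the sum of $\pm\kappa\wedge$ and the Higgs field. The Higgs field lowers $p$, so filtering by $p$ leaves Koszul complexes of $\kappa$. The zero locus of $\kappa$ is the union of the conormal bundles of the strata, and has codimension $n$. By Theorem \ref{DL}, the class of $\cG$ is $\sum_pq^p[\cE^p][\det U]$ times the top Chern class of $U$ localized by $\kappa$, where $q=1-\beta\xi$.

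We have $[\det U]\,c_n(U)=(-1)^nc_n(U^\vee)$. So the series \eqref{series} for $[j_*V]$ is
\[\sum_pq^p[\cE^p]\prod_x(\xi+qx)\cap[Y],\]
where $x$ runs over the Chern roots of $T_Y(-\log D)$. Putting $\xi=1$ gives
\[\hC[j_*V]=\sum_p(-y)^p[\cE^p]\prod_x(1-yx)\cap[Y].\]
By \eqref{RR}, the map $\Theta$ replaces $[\cE^p]$ by $\tau(\cE^p)$, the product by $c(T_Y(-\log D))^{-1}$, and $[Y]$ by $c(T_Y)\cap[Y]$. Finally, $[T_Y]-[T_Y(-\log D)]=\sum_i([L_i]-1)$.
\end{proof}

\section{Signatures of Hodge modules modulo $k$}
Let $K$ be a constructible complex on a compact variety $X$, with a perfect graded-Hermitian pairing $h:K\otimes\overline K\to\mathbb D_X$. Let $g:Z\to P$ be a test cycle modulo $k$, transverse to a Whitney stratification adapted to $K$, and put $2c=\dim P-\dim Z$. Pulling back $h$ and integrating gives a form on $H_c^{-c}(Z\setminus\partial Z,g^*K)$. After multiplication by $\ii^{c^2}$ it is Hermitian. We denote its signature modulo $k$ by $\sigma_Z(K,h)$.

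\begin{lemma}\label{witt}
The number $\sigma_Z(K,h)$ is unchanged by homotopies of $g$ through test cycles. It is also unchanged if $K$ is replaced by ${}^p\mathcal H^0K$, or if a perverse $K$ is replaced by $I^\perp/I$ for an isotropic subobject $I$.
\end{lemma}
\begin{proof}
The two replacements are cobordisms of self-dual complexes \cite{Y}. The cochains of $g^*K$ on $Z$ and $\partial Z$ form a Poincar\'e pair, whose boundary is a sum of $k$ copies of one Poincar\'e complex. A cobordism of $K$, or a transverse homotopy of $g$, gives a cobordism of pairs. Its boundary part consists of $k$ copies of one cobordism. By Novikov additivity, the signature changes by $\pm k$ times the signature of that cobordism.
\end{proof}

For a pure Hodge module $M$ of weight $w$ with polarization $S$, put
\[\sigma_Z(M)=\sigma_Z\bigl(K,\ii^wS(\cdot,\bar\cdot)\bigr).\]
Two polarizations differ by a self-adjoint semisimple automorphism with positive eigenvalues, whose square root is an isometry between them. So $\sigma_Z(M)$ does not depend on $S$. Summing over the weight-graded pieces gives a homomorphism $\sigma_Z:K_0(\MHM(X))\to\Z/k$, and $\sigma_Z(M(-1))=-\sigma_Z(M)$.

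Suppose that $M$ has strict support of dimension $d$ and generic variation $V$, and put $e=d-c$. By (P1), $\ii^wS(\cdot,\bar\cdot)$ is $\ii^{d^2}$ times the shift of $H$. The shift contributes the Koszul sign $(-1)^{de}$ on cohomology of degree $e$ \cite[(1.4.10)]{Sa3}. Since $\ii^{c^2+d^2}(-1)^{de}=(-1)^d\ii^{e^2}$, we obtain
\begin{equation}\label{normalization}
\sigma_Z(M[-d])=\text{signature of }\ \ii^{e^2}\!\int H(\alpha\wedge\alpha')\quad\bmod k.
\end{equation}
The form is taken on the middle intersection cohomology, relative to the boundary, of the preimage in $Z$ of the support of $M$. In particular,
\begin{equation}\label{IC}
\sigma_Z(IC'^H_X)=\sigma_Z(X).
\end{equation}

\begin{proposition}\label{push}
If $Y$ is smooth projective and $f:Y\to X$ is a morphism, then $\sigma_Z(f_*M)=\sigma_{f^*Z}(M)$ for all $M\in K_0(\MHM(Y))$.
\end{proposition}
\begin{proof}
We argue as in \cite{FPS}, and may assume $M$ pure of weight $w$. By proper base change and Lemma \ref{witt},
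\[\sigma_{f^*Z}(M)=\sigma_Z\bigl({}^p\mathcal H^0Rf_*K,\ii^wf_*S\bigr).\]
Let $P_l\subset\mathcal H^{-l}f_*M$ be the primitive part. Then $\mathcal H^0f_*M$ is the orthogonal sum of the $\eta^bP_{2b}$. By (P2), the form on this summand is $\ii^w(-1)^b=\ii^{w-2b}$ times a polarization of $P_{2b}$. So $\sigma_{f^*Z}(M)=\sum_b\sigma_Z(P_{2b})$. On the other hand,
\[f_*[M]=\sum_{l\geq0}(-1)^l\sum_{a=0}^l[P_l(-a)],\]
and applying $\sigma_Z$ gives the same sum.
\end{proof}

\begin{corollary}\label{degree}
Theorem \ref{modules} holds when $X$ is a point. It also holds, with $k=0$, when $X$ is smooth projective and $Z=P=X$.
\end{corollary}
\begin{proof}
For a point we may take $P=X$, by Proposition \ref{push}. By \eqref{normalization} and Proposition \ref{ncformula}, both sides are then $\Sign(Z)\sum_p(-1)^p\dim\gr_F^pM$. The second assertion follows by pushing forward to a point.
\end{proof}

\section{Explicit formula for clean variations}
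In this section $V$ is a clean variation in the normal crossing situation, and $r\geq1$.

\subsection{The Hermitian form on the Deligne extension}
Write $T_i=\exp(-2\pi\ii R_i)$, with the eigenvalues of $R_i$ in $(0,1)$. Then $R_i$ is a flat $H$-self-adjoint endomorphism of $V$ near $D_i$. On small enough neighborhoods the $R_i$ commute.

Take a polydisc with coordinates $z$ in which $D=\{z_1\cdots z_l=0\}$, and write $z^R=\prod_{i\leq l}z_i^{R_i}$. As $v$ runs over a basis of multivalued flat sections, the sections $z^Rv$ frame $\overline V$. Let $E$ be the smooth extension of $V$ to $Y$ framed by the sections $(z/|z|)^Rv$. It does not depend on the coordinates. In these frames $H$ and the $R_i$ are constant, and
\begin{equation}\label{frame}
\nabla=d+\ii\sum_{i\leq l}R_i\,d\arg z_i.
\end{equation}
So $H$ extends to a nondegenerate form on $E$. Choose an orthogonal splitting $E=E_+\oplus E_-$ into positive and negative definite subbundles.

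\begin{lemma}\label{hodgebundles}
As smooth bundles, $E_+\cong\bigoplus_{p\text{ even}}\cE^p$ and $E_-\cong\bigoplus_{p\text{ odd}}\cE^p$.
\end{lemma}
\begin{proof}
Fix metrics on the $L_i$. Let $\varphi:[0,\infty)\to[\frac12,\infty)$ be smooth, nondecreasing and constant near $0$, with $\varphi(x)\geq x$ and equality for $x\geq1$. For small $\epsilon>0$ put
\[\mu_i=\epsilon\,\varphi(\|s_i\|/\epsilon)/\|s_i\|.\]
The smooth automorphism $\prod_i\mu_i^{R_i}$ of $V$ takes $z^Rv$ to $z'^Rv$, where $z_i'=\mu_iz_i$ for $i\leq l$ and $z_i'=z_i$ otherwise. For $i\leq l$, the function $|z_i'|$ extends to a smooth positive function. So the automorphism extends to an isomorphism $\overline V\to E$.

Let $\mathcal D$ be the set of flags for which $H$ is nondegenerate on each $F^p$ and has sign $(-1)^p$ on $F^p\cap(F^{p+1})^\perp$. It suffices to show that, for small $\epsilon$, the image of the Hodge filtration of $\overline V$ lies in $\mathcal D$ at every point. By compactness we may work near the centre of one polydisc. There, for $i\leq l$,
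\[|z_i'|\geq C^{-1}\epsilon,\qquad\text{and}\qquad|z_i|\leq|z_i'|\leq C\epsilon\ \text{ whenever }z_i'\neq z_i.\]
We take $\arg z_i'\in[0,2\pi]$, chosen arbitrarily if $z_i=0$.

Let $R_i=A_i+N_i$ be the decomposition into semisimple and nilpotent parts. Choose $m$ such that all $mA_i$ have integer eigenvalues, and put $w_i=z_i^{1/m}$ for $i\leq l$. Let $\Pi(z)$ be the period map in the flat frame. By the nilpotent orbit theorem \cite[4.12]{Sd}, $z^{-N}\Pi(z)$ is holomorphic in $w$ and the remaining coordinates. Rotating $w_i$ by $e^{2\pi\ii/m}$ acts on it by $e^{2\pi\ii A_i}$, so its value $F_0$ at the origin is stable under the $A_i$. Near the origin write
\[z^{-N}\Pi(z)=\gamma(w)F_0,\]
with $\gamma$ a holomorphic matrix and $\gamma(0)=1$. By averaging we may take $\gamma$ equivariant. Decomposing it under the operators $\mathrm{ad}(mA_i)$ then gives
\[\gamma(w)=\sum_aw^a\gamma_a(z),\qquad|a_i|<m,\]
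where $\gamma_a$ is holomorphic, and is divisible by $z_i$ if $a_i<0$.

In the frame $z^Rv$, the Hodge filtration is $\sum_a\gamma_a(z)$ applied to $F_0$. Its image in $E$ is therefore, in the flat frame,
\[z'^N\gamma'F_0,\qquad\gamma'=\sum_aw'^a\gamma_a(z).\]
We compare this with $\Pi(z')=z'^N\gamma(w')F_0\in\mathcal D$. Change the variables $z_i\neq z_i'$ one at a time. Each change alters $\gamma_a$ by $O\bigl(|z_i'|\prod_{b\neq i,\,a_b<0}|z_b'|\bigr)$. Since every $a_b+m\geq1$, we get
\[\gamma'-\gamma(w')=O(\epsilon^{1/m}).\]
Our flag equals $u\,\Pi(z')$, where $u=z'^N\gamma'\gamma(w')^{-1}z'^{-N}$.

The matrices $z'^{\pm N}$ are bounded by a power of $|\log\epsilon|$. The Hodge norm at $\Pi(z')$ also differs from a fixed norm by at most such a factor. This is because period maps are Lipschitz for the Poincar\'e metric \cite[3.17]{Sd}, and $z'$ is at distance $O(\log|\log\epsilon|)$ from a base point. Hence $u-1$ tends to zero uniformly in the Hodge norm at $\Pi(z')$. As $\mathcal D$ is open and homogeneous under the unitary group of $H$, the flag $u\,\Pi(z')$ lies in $\mathcal D$ for small $\epsilon$.
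\end{proof}

\subsection{$L$-spaces}
For a commutative unital $C^*$-algebra $A$, let $\cL(A)$ be the $L$-space of perfect complexes of $A$-modules with Hermitian forms. It is the realization of a simplicial space $\Pn_\bullet(A)$ of Poincar\'e ads, and it is functorial in $A$. See \cite[\S13]{Ra}, \cite[Lecture 7]{Lu} and \cite[\S4.4]{C+}. The following data define a point of $\Pn_q(A)$:
\begin{itemize}
\item perfect cochain complexes $C_\Gamma$ for the faces $\Gamma$ of $\Delta^q$, with restriction maps;
\item graded-Hermitian pairings $C_\Gamma\otimes\overline{C_\Gamma}\to A$ of degree $-\dim\Gamma$, satisfying Stokes' formula and Poincar\'e--Lefschetz duality on every face.
\end{itemize}
Write $\cL=\cL(\CC)$. We use three standard facts.

(L1) There is a natural isomorphism $\pi_q\cL(A)\cong K_q^{top}(A)$ \cite{Mi,LN}. In particular, the odd homotopy groups of $\cL$ vanish, and the signature of the form multiplied by $\ii^{e^2}$ identifies $\pi_{2e}\cL$ with $\Z$. Moreover, $\cL\to\cL(C(\Delta^p))$ is an equivalence for all $p$. Passing to the diagonal of a bisimplicial space gives an equivalence
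\begin{equation}\label{topological}
\cL\xrightarrow{\ \simeq\ }\bigl|\,q\mapsto\Pn_q(C(\Delta^q))\,\bigr|.
\end{equation}

(L2) A class $\lambda\in[B,\cL]$ has a value $\langle\lambda,Z\rangle\in\Z/k$ on each compact oriented even-dimensional $\Z/k$-manifold $Z\to B$. To define it, triangulate $Z$ and represent the pullback of $\lambda$ by ads on the simplices, in the same way on all boundary copies. Glue the ads to a Poincar\'e pair and take its signature. As in Lemma \ref{witt}, the result is well defined modulo $k$. It is additive in $\lambda$.

(L3) For a closed manifold $B$, a class in $MU^{2c}(B)$, represented by $B'\to B$, determines a natural class in $[B,\cL]$ whose value on $Z$ is $\Sign(Z\times_BB')$. The ad of a transverse simplex consists of the de Rham complexes of the $\Gamma\times_BB'$. These are shifted by $c$, and the pairings are multiplied by the power of $\ii$ which preserves signatures.

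\subsection{A universal class}
\begin{proposition}\label{universal}
To vector bundles $E_+,E_-$ and line bundles $L_1,\dots,L_r$ on a closed manifold $B$ one can attach a class
\[\ell(E_+,E_-,L_1,\dots,L_r)\in[B,\cL]\]
which is natural under pullback and has the following property. For the bundles attached to a clean variation $V$ on $Y\setminus D$, and every test cycle $Z$ in $Y$, we have $\langle\ell,Z\rangle=\sigma_Z[j_*V]$.
\end{proposition}
\begin{proof}
\emph{Construction.} We make the following choices:
\begin{itemize}
\item a form $H$ on $E=E_+\oplus E_-$ which is the sum of a positive and a negative definite form;
\item commuting $H$-self-adjoint endomorphisms $\widehat R_i$ of $E$ with eigenvalues in $(0,1)$, for instance $\widehat R_i=\frac12$;
\item smooth sections $s_i$ of $L_i$ which are jointly transverse to zero, with zero sets $D_i$ and $D=\bigcup D_i$;
\item isomorphisms $L_{i,x}\cong L_{i,a}$ for $(a,x)$ in a neighborhood $U$ of the diagonal of $B\times B$, smooth and equal to the identity on the diagonal.
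\end{itemize}
For fixed $a$, the last choice makes $\omega_i=d_x\arg s_i(x)$ a closed form on $U_a\setminus D_i$, where $U_a$ is the slice of $U$ at $a$. On the trivial bundle with fibre $E_a$ over $U_a\setminus D$, consider
\[\nabla^a=d_x+\ii\sum_i\widehat R_i(a)\,\omega_i.\]
This connection is flat and preserves $H_a$. Its monodromy around $D_i$ is $\exp(-2\pi\ii\widehat R_i(a))$, which does not have the eigenvalue $1$.

Let $\mathcal S$ be the simplicial set of smooth simplices $\phi:\Delta^q\to B$ such that $\phi(\Delta^q)^2\subset U$ and all faces are transverse to the strata of $D$. By subdivision and transversality, $|\mathcal S|\to B$ is a weak equivalence.

Given $\phi\in\mathcal S_q$, put $A=C(\Delta^q)$. For a face $\Gamma$, let $C_\Gamma$ consist of the continuous families, indexed by $a\in\Delta^q$, of smooth $E_{\phi(a)}$-valued forms on $\Gamma$ which vanish on a common neighborhood of $\phi^{-1}D$. The differential is $\nabla^{\phi(a)}$, and the pairing is $a\mapsto\int_\Gamma H(\alpha\wedge\alpha')$.

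The horizontal families form a local system $\mathcal V$ of finitely generated free $A$-modules on $\Delta^q\setminus\phi^{-1}D$. By the Poincar\'e lemma with parameters,
\[C_\Gamma\simeq R\Gamma_c(\Gamma\setminus\phi^{-1}D,\mathcal V).\]
So $C_\Gamma$ is perfect, and its formation commutes with restriction of the parameter $a$ to a face. Near a point of $\phi^{-1}D_i$, the local fundamental group is abelian and contains an element $T$ such that $T-1$ is invertible on $\mathcal V$. Hence the extension of $\mathcal V$ by zero equals its derived direct image, and also $C_\Gamma\simeq R\Gamma(\Gamma\setminus\phi^{-1}D,\mathcal V)$. Poincar\'e--Lefschetz duality on $\Gamma\setminus\phi^{-1}D$ now shows that we have a Poincar\'e ad.

The maps which restrict both variables to a face compose strictly and preserve the pairings. So these ads define a map from the realization of $\mathcal S$ to the right side of \eqref{topological}. This is the class $\ell$.

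\emph{Naturality.} The construction commutes with pullback along maps transverse to the strata of $D$. Any two sets of choices are the restrictions to $B\times0$ and $B\times1$ of one set of choices on $B\times\R$. For the $\widehat R_i$, one moves each tuple linearly to $\frac12$. So $\ell$ is independent of the choices. It is natural for all maps, since every map is homotopic to a transverse one.

\emph{The flat case.} Let $(E,H)$ come from $V$, and let $s_i$ be the canonical sections. Take $\widehat R_i=\rho_iR_i+\frac12(1-\rho_i)$, where $\rho_i$ is a cut-off function equal to $1$ near $D_i$. Shrink $U$ so that its slices are small balls, and $\rho_i(a)=1$ whenever $\overline{U_a}$ meets $D_i$. In a frame as in \eqref{frame},
\[\nabla^a-\nabla=\ii\sum_{i\leq r}\widehat R_i(a)\,\omega_i-\ii\sum_{i\leq l}R_i\,d\arg z_i.\]
This is a closed form in $x$ with commuting skew-adjoint values. Its poles cancel, so it is smooth in $(a,x)$. The exponential of its primitive vanishing at $x=a$ is an isometry $E_a\to E_x$ which carries $\nabla^a$ to $\nabla$. For $a\notin D$, it is the only horizontal map which is the identity at $x=a$. By continuity, the local constructions agree everywhere.

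These isometries identify the ad of $\phi$ with the extension of scalars from $\CC$ of the ad $\Gamma\mapsto\Omega_c^\bullet(\Gamma\setminus\phi^{-1}D,\phi^*V)$, compatibly with faces. So the latter ads represent $\ell$. Glued over a transverse triangulation of $Z$, they compute the cohomology of $g^*j_!V$ with the pairing $\int H$. The assertion follows from \eqref{normalization}.
\end{proof}

\subsection{Identification of topological and Hodge-theoretic classes}
\begin{theorem}\label{clean}
If $V$ is clean, then $\sigma_Z[j_*V]=\sigma_Z\bigl(\hT[j_*V]\bigr)$ for every test cycle $Z$ in $Y$.
\end{theorem}
\begin{proof}
For bundles as in Proposition \ref{universal}, let $\ell'\in[B,\cL]$ be the class which (L3) attaches to
\[\bigl(\tau(E_+)-\tau(E_-)\bigr)\prod_i\bigl(1+c_1(L_i)\bigr)\in MU^{2*}(B).\]
By Lemma \ref{hodgebundles} and Propositions \ref{ncformula} and \ref{universal}, every clean variation satisfies
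\begin{equation}\label{defect}
\sigma_Z[j_*V]-\sigma_Z\bigl(\hT[j_*V]\bigr)=\langle\ell-\ell',Z\rangle.
\end{equation}

Let $B$ be a product of two Grassmannians and $r$ projective spaces, large enough to classify bundles of the given ranks on complexes of dimension $\leq2n$. It has cells only in even dimensions. It suffices to show that the universal class $\delta=\ell-\ell'$ vanishes on the $2n$-skeleton of $B$.

Suppose that $\delta$ vanishes on the $(2e-1)$-skeleton, where $0\leq e\leq n$. By (L1), its restriction to the $2e$-skeleton is given by a class $\delta_e\in H^{2e}(B,\Z)$. The value of $\delta$ on a closed $2e$-manifold $Z\to B$ is then $\langle\delta_e,[Z]\rangle$. Write $\delta_e$ as a homogeneous polynomial of degree $e$ in the Chern roots of $E_\pm$ and the classes $c_1(L_i)$.

Take $Z=\PP^e$, with smooth hypersurfaces $\{f_i=0\}$ of degrees $d_1,\dots,d_r$ in general position. For integers $0<b_i<d_i$, the line bundle $\cO(-\sum b_i)$ carries the logarithmic connection
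\[d+\sum_i\frac{b_i}{d_i}\,d\log f_i.\]
It is the Deligne extension of a clean local system of rank one and finite order. We may regard this local system as a variation of type $(0,0)$, where $H$ is positive, or of type $(1,-1)$, where $H$ is negative. Form a direct sum of $\operatorname{rk}E_+$ variations of the first kind and $\operatorname{rk}E_-$ of the second, with independent parameters $b_{ai}$.

By Corollary \ref{degree}, the left side of \eqref{defect} is zero for this variation and the test cycle $\PP^e$ itself. So the polynomial $\delta_e$ vanishes at all points
\[\Bigl(\bigl(-\textstyle\sum_ib_{ai}\bigr)_a,\ d_1,\dots,d_r\Bigr),\qquad0<b_{ai}<d_i.\]
Since $r\geq1$, this set contains arbitrarily large cubes of lattice points. Hence $\delta_e=0$, and the induction continues.
\end{proof}

\section{The integral Hodge index theorem and the orbit space $X/G$}
\subsection{Degeneration of clean variations}
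\begin{proof}[Proof of Theorem \ref{modules}]
Call a class \emph{good} if the asserted equality holds for all test cycles. Good classes form a subgroup. By Theorem \ref{lift} and Proposition \ref{push}, goodness is preserved by direct images from smooth projective varieties. On such a variety $Y$, it can be checked with $P=Y$.

We use induction on the dimension $n$ of the support, for all $X$ at once. The case $n=0$ follows from Corollary \ref{degree}. Let $n>0$, and write $\equiv$ for equality modulo modules with support of smaller dimension. It is enough to treat a pure module with irreducible strict support of dimension $n$. By Chow's lemma and resolution of singularities, its class is $\equiv\pm f_*[j_*V]$ for some $(Y,D,V)$ in the normal crossing situation. So we must show that $[j_*V]$ is good.

After adding a general hypersurface of large degree, we may assume that $\cO(D)$ is very ample. Let $s$ be its canonical section, and let $s'$ be a section whose divisor is transverse to all strata of $D$. For $\lambda\neq0$, the divisor $D_\lambda=\{s+\lambda s'=0\}$ meets each stratum of $D$ in the same subscheme as $\{s'=0\}$ does. Outside $D$, it is smooth for all but finitely many $\lambda$. So $D+D_\lambda$ has normal crossings for small $\lambda\neq0$.

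Choose a root of unity $\zeta\neq1$ which is not an eigenvalue of any $T_i$. Let $\chi$ be the rank one variation of type $(0,0)$ on $\CC^*$ with monodromy $\zeta$. On $(Y\setminus D)\times\mathbb A^1$ consider the function
\[\phi=1+t\,s'/s.\]
The polarizable variation $V\otimes\phi^*\chi$, defined where $\phi\neq0$, extends to a pure Hodge module $M$ on $Y\times\mathbb A^1$ \cite[3.21]{Sa2}. Put $M_\lambda=\psi_{t-\lambda}M$.

Along $(Y\setminus D)\times0$ we have $\phi=1$, so $M_0$ restricts to $V[n]$ on $Y\setminus D$. Thus
\[[M_0]\equiv(-1)^n[j_*V].\]
For small $\lambda\neq0$, the module $M_\lambda$ restricts to a shifted variation on the complement of $D+D_\lambda$. Its local monodromy is $\zeta^{-1}T_i$ around $D_i$ and $\zeta$ around $D_\lambda$, so this variation is clean. By Theorem \ref{clean} and induction, $M_\lambda$ is good. By Theorem \ref{specialization} of the Appendix, $M_0$ is good. By induction again, so is $[j_*V]$.
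\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{modules} to $IC'^H_X$, and use \eqref{IC} and Proposition \ref{detect}.
\end{proof}

\subsection{Finite quotient spaces}
In Corollary \ref{quotient}, $X_Z$ is a Witt space with boundary, of some dimension $2e$, on which $G$ acts. Its $G$-signature is the difference of the positive and negative representations for the Hermitian form in \eqref{normalization}.

\begin{proof}[Proof of Corollary \ref{quotient}]
We have $M_{\mathrm{triv}}=IC'^H_{X/G}$ by \cite[Lemma 5.6]{CMSS}, so the first assertion is Theorem \ref{main} for $X/G$. Since $\pi$ is finite, the canonical polarization of $IC^H_X$ pushes forward to a $G$-invariant polarization, for which the isotypic decomposition is orthogonal. By \eqref{normalization}, the multiplicity of $\rho$ in $\Sign_G(X_Z)$ is $\sigma_Z(M_\rho)$ modulo $k$. Now apply Theorem \ref{modules}.
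\end{proof}

\begin{example}\label{ex1}
Let $G=\Z/4$ act freely on a simply connected smooth projective surface $X$, as in the Godeaux--Serre construction, and put $Y=X/G$. Let $\rho$ be a faithful character and $L$ the flat line bundle of $M_\rho$. Then
\[MHC_1(M_\rho)-MHC_1(M_{\mathrm{triv}})=([L]-1)\,[\cO_Y\oplus\Omega_Y^1\oplus\Omega_Y^2].\]
This class has rank $0$, first Chern class $4c_1(L)=0$, and vanishing rational Chern character. As $H^4(Y,\Z)$ is torsion free, the class is zero in integral topological $K$-theory.

Let $Z$ be a sphere with four discs removed, mapped to $Y$ so that all boundary circles go to the same generator of $\pi_1(Y)$. This is a test cycle modulo $4$, and $\sigma_Z(M_{\mathrm{triv}})=0$. The signature for $M_\rho$ is, up to sign, that of the clean local system on $\PP^1$ with four residues $\frac14$. Its Deligne extension has degree $-1$. By Proposition \ref{ncformula} and Corollary \ref{degree}, this signature is $2\cdot(-1)+4=2$. So two Hodge modules with the same class $MHC_1$ in $K_0^{top}(Y)$ have different signatures modulo $4$.
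\end{example}

\begin{example}\label{ex2}
The quotient $\PP^2/\mu_3=\PP(1,1,3)$ has rational intersection form $\langle3\rangle$, whose Witt class has a nonzero second residue at $3$. The Witt class of a closed manifold is an integer multiple of $\langle1\rangle$. So in the $L$-homology of $\Q$, the fundamental class of this quotient is not an integral combination of classes of smooth varieties.
\end{example}

\section{Appendix: Specialization theorems}
\begin{theorem}\label{specialization}
Let $Y$ be smooth projective of dimension $n$, let $M$ be a pure Hodge module on $Y\times\mathbb A^1$, and put $M_\lambda=\psi_{t-\lambda}M$.
\begin{enumerate}
\item For all but finitely many $\lambda$, we have $\hC(M_\lambda)=\hC(M_0)$.
\item For each test cycle $Z$ in $Y$ and all sufficiently small $\lambda$, we have $\sigma_Z(M_\lambda)=\sigma_Z(M_0)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $\Sigma^*\subset\mathbb A^1\setminus0$ be the cofinite set of $\lambda$ for which $Y\times\lambda$ is noncharacteristic, and put $\Sigma=\Sigma^*\cup\{0\}$. Let $V_\bullet$ be the Kashiwara--Malgrange filtration of the right module $\cM$ along $t=0$. On $Y\times\Sigma$ set
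\[\mathcal N=\bigoplus_p\mathcal N_p,\qquad\mathcal N_p=\gr^F_{p-1}V_{<0}\cM.\]
This is a graded $\mathrm{Sym}\,T_Y$-module with $\cO$-coherent pieces.

By strict specializability \cite[3.2.1]{Sa1}, the map $t:F_pV_\alpha\to F_pV_{\alpha-1}$ is bijective for $\alpha<0$. So $t$ is injective on $\mathcal N$, and $\mathcal N/t\mathcal N$ has a finite filtration whose associated graded is
\[\bigoplus_p\ \bigoplus_{-1\leq\alpha<0}\gr^F_{p-1}\gr^V_\alpha\cM=\gr^F\cM_0.\]
For $\lambda\in\Sigma^*$, the $V$-filtration along $t=\lambda$ is the $(t-\lambda)$-adic filtration. So in the same way $t-\lambda$ is injective on $\mathcal N$, with cokernel $\gr^F\cM_\lambda$.

Over $\Sigma^*$, the characteristic variety of $\cM$ is finite over $T^*Y\times\Sigma^*$. Thus for $p\gg0$ the cokernel of $T_Y\otimes\mathcal N_{p-1}\to\mathcal N_p$ vanishes over $\Sigma^*$. For $p\gg0$ it also vanishes modulo $t$, hence everywhere by Nakayama's lemma.

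So $\mathcal N$ is a graded coherent sheaf on $T^*Y\times\Sigma$. It is flat over $\Sigma$, and its fibres have support of codimension at least $n$. It defines a class in $CK^n(T^*Y(-1)\times\Sigma)$. By Theorem \ref{DL}, the restriction of this class to the fibre at any $\lambda\in\Sigma$ is $[\cG(M_\lambda)]$. The class extends over $\mathbb A^1$ by the localization sequence, so all these restrictions agree by homotopy invariance.

(2) Let $M$ have weight $w$ and polarization $S$, and write $\psi=\psi_{t-\lambda}$. We first show that, for every $\lambda$,
\begin{equation}\label{psi}
\sigma_Z(M_\lambda)=\sigma_Z\bigl(\psi K,\ii^{w-1}\psi S\bigr).
\end{equation}
Since $N$ is skew-adjoint, $W_{w-2}^\perp=W_{w-1}$. By Lemma \ref{witt}, we may replace $\psi K$ on the right by $\gr^W_{w-1}\psi K$. This is the orthogonal sum of the $N^bP_{2b}$, where $P_l$ is the primitive part of weight $w-1+l$. By (P3), the form on this summand is $\ii^{w-1}(-1)^b=\ii^{w-1+2b}$ times a polarization of $P_{2b}$. So the right side of \eqref{psi} is $\sum_b\sigma_Z(P_{2b})$. The left side is the same, because $[M_\lambda]=\sum_l\sum_{a=0}^l[P_l(a)]$.

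Choose an algebraic Whitney stratification of $Y\times\mathbb A^1$ which is adapted to $K$ and to $Y\times0$, and satisfies Thom's condition $a_t$. Make $g:Z\to Y$ transverse to the strata in $Y\times0$. Since $Z$ is compact, $g$ is then transverse to the strata of $Y\times\lambda$ for all $\lambda$ in a small disc $\Delta$.

Pullback by $g\times\mathrm{id}_\Delta$ therefore commutes with nearby cycles \cite[\S4.3]{S1}. By Thom's isotopy lemma, the direct images of $(g\times\mathrm{id})^*K$ from $Z\times\Delta$ and $\partial Z\times\Delta$ are locally constant on $\Delta\setminus0$. Nearby cycles also commute with proper direct images. We obtain
\[H^*(Z,\partial Z;g^*\psi_tK)\cong H^*(Z,\partial Z;g^*\psi_{t-\lambda}K),\qquad\lambda\in\Delta.\]
On both sides the pairing is induced, with the same shift convention, by the natural map $\psi K\otimes\psi\overline K\to\psi(K\otimes\overline K)[-1]$ followed by $S$. The base change isomorphisms respect this map. So the two forms are isometric, and \eqref{psi} completes the proof.
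\end{proof}

\end{document}
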